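# The asymptotic shape of the contact process has no vertex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the geometry of the asymptotic shape of the supercritical contact process on $\mathbb Z^d$, $d\ge2$, either classical or in an i.i.d. environment with bounded, uniformly supercritical rates. We show that this shape has no vertex. In the plane its boundary is therefore a $C^1$ curve, and in no dimension is it a polytope. For the classical process, this holds at every supercritical rate. We prove that an open path confined near a point moving with the front is unlikely to overtake the front, whereas a vertex would force such paths to appear.

*AMS subject classifications.* Primary 60K35; secondary 82B43.

*Key words.* Random growth, contact process, random environment, asymptotic shape, differentiability.

## 1. Introduction

This paper deals with the geometry of the asymptotic shape of the contact process on $\mathbb Z^d$, $d\ge 2$. In this model, infected sites recover at rate $1$ and the infection crosses the edge $e$ at rate $\lambda_e$. The classical process has $\lambda_e=\lambda$ for every $e$, and it can survive if and only if $\lambda$ exceeds a critical value $\lambda_c(\mathbb Z^d)$. In a random environment, the $\lambda_e$ are random.

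Suppose that the rates are stationary and ergodic, with values in a compact subset of $(\lambda_c(\mathbb Z^d),+\infty)$. Garet and Marchand [9] proved that, on survival, the set of sites reached by time $t$ is asymptotic to $tA_\mu$, where $A_\mu$ is the unit ball of a deterministic norm $\mu$. For the classical process this is due to Durrett and Griffeath [7], Bezuidenhout and Grimmett [3] and Durrett [6].

Our main result is that, when the rates are i.i.d., *the convex body $A_\mu$ has no vertex*: at no boundary point do the outer normals span $\mathbb R^d$. In particular,
$$d=2\quad\Longrightarrow\quad \partial A_\mu\text{ is a } C^1\text{ curve}.$$
This includes the classical contact process for every $\lambda>\lambda_c(\mathbb Z^d)$.

Shape theorems are proved by subadditivity, which shows that the shape is convex and symmetric but says little more. For the contact process, later work gave large deviation estimates [10] and the continuity of $A_\mu$ in $\lambda$ [11]. To our knowledge, no regularity of $\partial A_\mu$ beyond convexity was known for any supercritical rate.

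The question has a longer history in first-passage percolation. Durrett and Liggett [8] found flat edges for certain laws with an atom. Damron and Hochman [4] and Auffinger and Damron [1] obtained nonpolygonal shapes for special laws. Häggström and Meester [12] showed that every symmetric convex body is the shape of some stationary model, so one cannot expect regularity without some independence. Bakhtin and Dow [2] proved differentiability for models in continuous space.

On the lattice, differentiability in all directions is very recent. It was obtained by OpenAI [16] for planar first-passage percolation with Gamma weights, together with strict convexity in the exponential case, and by Janjigian, Rassoul-Agha and Seppäläinen [13] for the planar corner growth model. These are the closest earlier results, although nothing from them is used below.

In those models, passage times are optima over static weights and extinction is impossible. The contact process lacks both features. Its randomness is renewed in time, so an infection that is delayed cannot follow the rest of a fast path. Its extinction probability is also close to $1$ when $\lambda$ is close to $\lambda_c$. We therefore work directly with open paths in space–time.

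Fix $v\in\partial A_\mu$, and consider paths that stay within a distance of order $K$ of the moving point $tv$. The proof has three parts.

- For large $K$, such a path is unlikely to overtake the front by an amount of order $K$. Otherwise, the infection could move sideways at almost no cost, choose the best of many independent tubes, and beat its own asymptotic speed.
- Such a path is also unlikely to last for a time $K^{d+2}$, since a slight acceleration of all clocks would make it overtake the front.
- If $v$ is a vertex, a renormalization argument shows that at every scale, with probability bounded below, some confined path either lasts for a long time or gains on the front during some random time interval.

The second part provides a scale at which the first and third contradict each other. Perturbing the parameters in a thin region is a classical device for bounding fluctuations from below; see Wehr and Aizenman [18], Newman and Piza [15], and Dembin, Elboim and Peled [5]. The renormalization follows the pattern of Kesten's finite-size criterion [14, Chapter 5].

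We do not prove strict convexity. In dimension $d\ge3$ we exclude vertices but not edges. We also keep the assumption of [9] that all rates are supercritical.

## 2. Model and results

### 2.1. Environment

We write $\|x\|=\max_i|x_i|$, $\|x\|_1=\sum_i|x_i|$ and $B_r=\{x\in\mathbb Z^d:\|x\|\le r\}$. For $y\in\mathbb R^d$, $[y]$ is a nearest point of $\mathbb Z^d$. The letters $A,B,C,c$ denote positive constants that may change from line to line.

Let $\lambda_c(\mathbb Z^d)<\lambda_{\min}\le\lambda_{\max}<+\infty$. An environment is a family $\lambda=(\lambda_e)$ of numbers in $[\lambda_{\min},\lambda_{\max}]$, indexed by the edges of $\mathbb Z^d$. We fix a law $\nu$ under which the $\lambda_e$ are i.i.d. They may be constant.

### 2.2. Graphical construction

Under $\mathbb P_\lambda$, each edge $e$ carries a Poisson process of *bridges* on $\mathbb R$ with intensity $\lambda_e$, and each site carries a Poisson process of *deaths* with intensity $1$. These processes are independent. An *open path* is a right-continuous, piecewise constant map $\gamma:[s,t]\to\mathbb Z^d$ that jumps only across bridges and meets no death. Its *duration* is $t-s$.

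Let $\xi_t^S$ be the set of endpoints of the open paths on $[0,t]$ that start in $S$. We set
$$\tau^S=\inf\{t:\xi^S_t=\varnothing\},\qquad t(x)=\inf\{t:x\in\xi^0_t\},$$
$$\mathbb P=\int\mathbb P_\lambda\,d\nu(\lambda),\qquad \overline{\mathbb P}=\int\mathbb P_\lambda(\,\cdot\mid\tau^0=+\infty)\,d\nu(\lambda).$$
We use three standard properties.

- *Invariance.* $\mathbb P$ is invariant under translations by $\mathbb Z^d\times\mathbb R$ and ergodic under the spatial ones. Each $\mathbb P_\lambda$ is invariant under time reversal.
- *Independence.* Under $\mathbb P$, the families of open paths contained in disjoint sets of sites are independent.
- *FKG inequality.* Events asserting the existence of an open path with prescribed properties are positively correlated under $\mathbb P$. Indeed, they are so under each $\mathbb P_\lambda$, their probabilities increase with $\lambda$, and $\nu$ is a product measure.

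### 2.3. Known results

There exist $A,B,M,\rho>0$ such that, for every environment, every $y\in\mathbb Z^d$ and every $t\ge0$,
$$\mathbb P_\lambda(\tau^0=+\infty)\ge\rho,\tag{1}$$
$$\mathbb P_\lambda(t<\tau^0<+\infty)\le Ae^{-Bt},\tag{2}$$
$$\mathbb P_\lambda\big(t(y)\ge M\|y\|+t,\ \tau^0=+\infty\big)\le Ae^{-Bt},\tag{3}$$
$$\mathbb P_\lambda\big(\xi^0_t\ne\varnothing,\ y\in\xi_t^{\mathbb Z^d}\setminus\xi^0_t\big)\le Ae^{-Bt}\quad\text{if }t\ge M\|y\|.\tag{4}$$
Estimates (1)–(3) are part of [9, Proposition 5], and (4) is established in its proof [9, Section 6.3]. By (1), $\overline{\mathbb P}\le\rho^{-1}\mathbb P$.

The shape theorem [9, Theorem 3] includes the following statement. Almost surely on $\{\tau^0=+\infty\}$, for every $\alpha\in(0,1)$ and all large $t$,
$$\xi^0_t\text{ and }\xi_t^{\mathbb Z^d}\text{ coincide on }\mathbb Z^d\cap(1-\alpha)tA_\mu.\tag{5}$$

Finally, $\mu(x)=\lim_n\overline{\mathbb E}\sigma(nx)/n$, where $\sigma$ is the essential hitting time of [9]. The sequence $\overline{\mathbb E}\sigma(nx)$ is subadditive up to a constant independent of $x$, and $\overline{\mathbb E}|\sigma(x)-t(x)|\le C\log(1+\|x\|)$; see [9, Corollary 16, Lemma 18 and Section 5]. Hence
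$$\forall x\in\mathbb Z^d\qquad \overline{\mathbb E}\,t(x)\ge\mu(x)-C\log(2+\|x\|).\tag{6}$$

### 2.4. Vertices and the moving frame

For $v\in\mathbb R^d$ with $\mu(v)=1$, let
$$\partial\mu(v)=\{p\in\mathbb R^d:\ p\cdot v=1\text{ and }p\cdot x\le\mu(x)\text{ for all }x\}.$$
This set is nonempty, convex and compact. We call $v$ a *vertex* of $A_\mu$ if $\partial\mu(v)$ spans $\mathbb R^d$.

Once $v$ is fixed, we attach to each path $\gamma$ its position in the moving frame,
$$X(t)=X_\gamma(t)=\gamma(t)-tv.$$
For $p\in\partial\mu(v)$, the number $p\cdot X(t)$ is the lead of $\gamma$ over the hyperplane $\{p\cdot x=t\}$, which supports $tA_\mu$. We define two events:
$$F(K,n)=\{\text{some open path on }[0,n]\text{ has }\sup\|X\|\le K\},$$
$$G_p(K,D,n)=\{\text{some open path on }[0,n]\text{ has }\sup\|X\|\le DK\text{ and }p\cdot(X(n)-X(0))\ge K\}.$$

### 2.5. Organization of the paper and results

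**Theorem 1.** *For every $d\ge2$, the asymptotic shape $A_\mu$ has no vertex.*

**Corollary 2.** *If $d=2$, then $\mu$ is $C^1$ on $\mathbb R^2\setminus\{0\}$ and $\partial A_\mu$ is a $C^1$ curve. For every $d\ge2$, $A_\mu$ is not a polytope, and $\mu$ is differentiable at the nonzero points of the coordinate axes and of the main diagonals.*

In Section 3 we prove the next two statements, which hold for every $v$ with $\mu(v)=1$.

**Theorem 3.** *Let $p$ be an extreme point of $\partial\mu(v)$. For every $D\ge1$,*
$$\lim_{K\to+\infty}\ \sup_{K/D\le n\le K^D}\mathbb P\big(G_p(K,D,n)\big)=0.$$

**Corollary 4.** $\displaystyle\lim_{K\to+\infty}\mathbb P\big(F(K,K^{d+2})\big)=0$.

If $v$ is a vertex, we can choose extreme points $p_1,\dots,p_d$ of $\partial\mu(v)$ that form a basis of $\mathbb R^d$. Section 4 gives the following lower bound.

**Theorem 5.** *Let $v$ be a vertex. There exist $\beta,\eta\in(0,1)$ such that, for all $n\ge K\ge4$, the following event has $\mathbb P$-probability at least $\eta$. There is an open path on some interval $[s,t]\subset[-3n,3n]$, with $\sup\|X\|\le3K$, such that*
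$$t-s\ge\beta n\qquad\text{or}\qquad\max_i\,p_i\cdot(X(t)-X(s))\ge\beta K.$$

Theorem 1 and Corollary 2 are deduced in Section 5. Throughout, we rely on two tools for building open paths, whose proofs are deferred to Section 6. Let $W_r$ be the set of $(x,t)$ with $\|x\|\le e^{\sqrt r}$ and $|t|\le e^{\sqrt r}$.

**Proposition 6.** *There exist $\kappa\ge1$ and events $U_r$, $r=1,2,\dots$, with $\mathbb P(U_r^c)\le Ae^{-Br}$, such that the following hold on $U_r$.*

(i) *If $\gamma$ is open on $[s,t]$ and $(\gamma(s),s)\in W_r$, then $\|\gamma(t)-\gamma(s)\|\le\kappa(t-s+r)$.*

(ii) *Let $\gamma,\gamma'$ be open paths in $W_r$, each of duration at least $2r$. Suppose that $\gamma$ ends at $(x,t)$, that $\gamma'$ starts at $(x',t')$, and that $t'-t\ge\kappa(\|x'-x\|+r)$. Then some open path agrees with $\gamma$ until time $t-2r$ and with $\gamma'$ from time $t'+2r$ on.*

(iii) *Let $\gamma$ be as in* (ii) *and let $y$ be a site with $\|y\|\le e^{\sqrt r}$. Then some open path with the same starting point as $\gamma$ visits $y$ by time $t+\kappa(\|y-x\|+r)$.*

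In our applications, the starting points and durations of all paths are bounded by a fixed power of $r$. By (i), these paths lie in $W_r$ when $r$ is large, and we will not check this again.

**Proposition 7.** *Let $u\in\mathbb R^d\setminus\{0\}$ and $\varepsilon>0$. With $\mathbb P$-probability tending to $1$ as $K\to+\infty$, some open path on $[0,K\mu(u)]$ starts within distance $\varepsilon K$ of $0$ and ends within distance $\varepsilon K$ of $Ku$.*

## 3. Confined paths do not overtake the front

### 3.1. A direction with no cost

**Lemma 8.** *Let $p$ be an extreme point of $\partial\mu(v)$. There exists $w\notin\mathbb Rv$ with $p\cdot w=0$ such that*
$$0\le\mu(Rv+aw)-R\le|a|\,\mu(w)\qquad(R\ge0,\ a\in\mathbb R),$$
*and $\mu(Rv+aw)-R\to0$ as $R\to+\infty$ for each $a\ge0$.*

*Proof.* The affine hyperplane $\{q:q\cdot v=1\}$ has dimension at least $1$, and $p$ is not an interior point of $\partial\mu(v)$ in it. So there is $w_0\notin\mathbb Rv$ with $q\cdot w_0\le p\cdot w_0$ for all $q\in\partial\mu(v)$. Put $w=w_0-(p\cdot w_0)v$. Then
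$$\max_{q\in\partial\mu(v)}q\cdot w=p\cdot w=0.$$
The two inequalities follow from $p\cdot x\le\mu(x)$ and from the triangle inequality. The limit of $\mu(Rv+aw)-R$ is the one-sided derivative of $\mu$ at $v$ in the direction $aw$. This derivative equals $\max_{q\in\partial\mu(v)}q\cdot(aw)$ by [17, Theorem 23.4]. ∎

### 3.2. Proof of Theorem 3

Suppose that $\mathbb P(G_p(K,D,n))$ stays bounded below along a sequence $K\to+\infty$, with $n=n(K)\in[K/D,K^D]$. We will build a site $x$ that violates (6). All limits are taken along this sequence.

Take $w$ from Lemma 8, multiplied by a positive constant so that its distance to $\mathbb Rv$ is at least $6D$. Fix $\varepsilon>0$ with
$$2\varepsilon<1/D\qquad\text{and}\qquad(28\kappa^2+3\|p\|_1)\,\varepsilon<1/4.$$
Set $r=\lceil\varepsilon K\rceil$ and $g=7\kappa^2r$.

*Fixing the endpoints.* The possible starting points and endpoints of a path realizing $G_p(K,D,n)$ can be covered by a bounded number of translates of $B_r$. We select the most likely pair of translates and move the first one to the origin. This gives $c_1\in(0,1)$, independent of $K$, and a site $b$ with
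$$p\cdot b\ge n+K-2\|p\|_1r,\qquad\|b\|\le CK^D,$$
such that the event
$$\Gamma=\{\text{some open path on }[0,n]\text{ goes from }B_r\text{ to }b+B_r\text{ and has }\sup\|X\|\le2DK\}$$
has probability at least $c_1$.

*Choosing the target.* For $L,R\ge1$ and integers $j\ge1$, put
$$u_j=Rv+jw,\qquad u'_j=Rv+(L-j)w,\qquad\varphi(j)=\mu(u_j)+\mu(u'_j)-2R.$$
By Lemma 8, $0\le\varphi(j)\le(2j+L)\mu(w)$ and $\limsup_{R\to\infty}\varphi(j)\le(j-L)^+\mu(w)$. By dominated convergence, we can fix first $L$ and then $R$ so that
$$\sum_{j\ge1}\varphi(j)(1-c_1)^{j-1}\le\rho/4.\tag{7}$$
Let
$$x=b+[K(2Rv+Lw)],\qquad Z=\frac{t(x)-p\cdot x}{K}.$$
Then
$$p\cdot x\ge n+(2R+1)K-3\|p\|_1r.\tag{8}$$
Since $\|x\|\le CK^D$ and $p\cdot x\le\mu(x)$, inequality (6) gives
$$\liminf\overline{\mathbb E}Z\ge0.\tag{9}$$

*A fast route.* Let $\Gamma_j$ be the translate of $\Gamma$ by the space–time vector $([Ku_j],\,2g+K\mu(u_j))$. It only involves sites within distance $2DK+1/2$ of the line $jKw+\mathbb Rv$. These tubes are disjoint, so the $\Gamma_j$ are independent. The first index $J$ for which $\Gamma_J$ occurs thus satisfies $\mathbb P(J\ge j)\le(1-c_1)^{j-1}$. By (7), $\overline{\mathbb E}\varphi(J)\le1/4$.

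For a given $j$, consider four open paths:

1. a path of duration $2r$ starting from $(0,0)$;
2. a path of duration $K\mu(u_j)$, starting in $B_r$ at time $g$ and ending within distance $r$ of $Ku_j$;
3. a path realizing $\Gamma_j$;
4. a path of duration $K\mu(u'_j)$, starting in $b+[Ku_j]+B_r$ at time $3g+K\mu(u_j)+n$ and ending within distance $r+1$ of $x$.

The first exists $\overline{\mathbb P}$-almost surely. For each fixed $j$, the second and fourth exist with probability tending to $1$, by Proposition 7. All four have duration at least $2r$ when $K$ is large.

On $U_r$, the first path ends in $B_{3\kappa r}$. The three spatial gaps between consecutive paths are then at most $(3\kappa+1)r$, while the time gaps are at least $g-2r\ge\kappa(3\kappa+2)r$. Proposition 6(ii) joins the four paths, and Proposition 6(iii) gives
$$t(x)\le4g+n+K\mu(u_j)+K\mu(u'_j).$$
By (8) and the choice of $\varepsilon$, this implies $Z\le\varphi(j)-3/4$ for large $K$. As $J$ is tight,
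$$\overline{\mathbb P}\big(Z\le\varphi(J)-3/4\big)\to1.\tag{10}$$

*Uniform integrability.* Let $\Gamma'_j$ be the translate of $\Gamma$ by $([Ku_j],\,C'jK)$, where $C'$ is a large constant. These events are again independent. Let $J'$ be the first index for which one of them occurs.

A path realizing $\Gamma'_j$ starts within distance $CjK$ of the origin and ends within distance $CjK$ of $x$, where $C$ does not depend on $C'$. If $C'$ is large enough, Proposition 6(ii) joins path 1 directly to it, and Proposition 6(iii) leads from it to $x$. Therefore
$$t(x)\le n+2C'J'K\qquad\text{on }\{\tau^0=+\infty\}\cap U_r\cap\{J'\le K\}.$$
On this event $Z\le2C'J'$, because $p\cdot x\ge n$. Its complement has $\overline{\mathbb P}$-probability at most $Ce^{-cK}$, and $\overline{\mathbb E}\,t(x)^4\le CK^{4D}$ by (1) and (3). By the Cauchy–Schwarz inequality, $\overline{\mathbb E}(Z^+)^2$ is thus bounded.

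Together with (10), this gives $\limsup\overline{\mathbb E}Z\le1/4-3/4<0$, which contradicts (9). ∎

### 3.3. Proof of Corollary 4

Let $p$ be an extreme point of $\partial\mu(v)$. Put $n=K^{d+2}$, $a=4\|p\|_1+2$ and $\theta=1+aK/n$. For large $K$ we have $\theta\le2$.

Divide the times of all bridges and deaths by $\theta$. The new configuration has the law $\mathbb P^\theta$ in which all intensities are multiplied by $\theta$. If $\gamma$ realizes $F(K,n)$, then $\gamma'(t)=\gamma(\theta t)$ is open on $[0,n/\theta]$ in the new configuration, and
$$X_{\gamma'}(t)=X_\gamma(\theta t)+(\theta-1)tv.$$
Hence $\sup\|X_{\gamma'}\|\le(1+a\|v\|)K$ and
$$p\cdot\big(X_{\gamma'}(n/\theta)-X_{\gamma'}(0)\big)\ge aK/2-2\|p\|_1K=K.$$
So $\mathbb P(F(K,n))\le\mathbb P^\theta(G)$, where $G=G_p(K,D,n/\theta)$ and $D=\max(d+2,\,1+a\|v\|)$.

The event $G$ only depends on the bridges and deaths in the region
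$$\{(x,t):0\le t\le n,\ \|x-tv\|\le DK\}.$$
Under $\mathbb P_\lambda$, their number $\mathcal N$ is Poisson with mean $I\le CnK^d$. On this region, the density of $\mathbb P^\theta_\lambda$ with respect to $\mathbb P_\lambda$ is $\theta^{\mathcal N}e^{-(\theta-1)I}$. Its second moment is
$$e^{(\theta-1)^2I}\le e^{CK^{d+2}/n}=e^C.$$
The Cauchy–Schwarz inequality gives $\mathbb P^\theta(G)\le e^{C/2}\,\mathbb P(G)^{1/2}$, which tends to $0$ by Theorem 3. ∎

## 4. Renormalization at a vertex

In this section we prove Theorem 5. Put $\delta=K/n\in(0,1]$, and follow a path through
$$Y(t)=(X(t),\delta t)\in\mathbb R^{d+1}.$$
Unless stated otherwise, constants do not depend on $K$ or $\delta$.

### 4.1. A family of linear forms

For $Y=(X,u)\in\mathbb R^d\times\mathbb R$ and $\alpha\in[1,2]$, define
$$\Sigma(Y)=\sum_{k=1}^dp_k\cdot X-u,\qquad\ell_{i,\alpha}(Y)=p_i\cdot X+3u+\alpha\Sigma(Y),\qquad\Psi_\alpha=\max_{1\le i\le d}\ell_{i,\alpha}.$$
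Fix $C_1\ge1$ such that $|\ell_{i,\alpha}(Y)|\le C_1\|Y\|$ for all $i,\alpha,Y$.

**Lemma 9.** *There exist $C_2\ge1$ and $\beta\in(0,1)$ such that the following hold whenever $u\ge0$.*

(a) *If $1\le\alpha<\alpha'\le2$ and $\Psi_{\alpha'}(Y)>0$, then $\Psi_\alpha(Y)\ge(\alpha'-\alpha)\|Y\|/C_2$.*

(b) *If $\Psi_1(Y)>0$, then $\max(u,\,p_1\cdot X,\dots,p_d\cdot X)\ge\beta\|Y\|$.*

*Proof.* (a) Write $\Psi=\Psi_\alpha(Y)$ and $\Sigma=\Sigma(Y)$. Summing $\ell_{i,\alpha}(Y)\le\Psi$ over $i$ gives
$$(1+d\alpha)\Sigma+(1+3d)u\le d\Psi,$$
so $u\le\Psi^++\Sigma^-$. Moreover, $p_i\cdot X\le\Psi^++2\Sigma^-$ for each $i$, and $\sum_ip_i\cdot X=\Sigma+u\ge-\Sigma^-$. Since the $p_i$ form a basis, it follows that $\|Y\|\le C(\Psi^++\Sigma^-)$.

Finally, $0<\Psi_{\alpha'}(Y)=\Psi+(\alpha'-\alpha)\Sigma$ gives $\Sigma^-\le\Psi^+/(\alpha'-\alpha)$. As $Y\ne0$, this proves (a).

(b) Let $m\ge0$ be the maximum in the statement. For some $i$ we have $p_i\cdot X+2u+\sum_kp_k\cdot X>0$, so $\sum_kp_k\cdot X>-3m$. Thus $-(d+2)m\le p_k\cdot X\le m$ for every $k$, and $\|Y\|\le Cm$. ∎

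### 4.2. The recursion

Define scales by
$$K_0=K,\qquad K_{j+1}=40\,C_1C_2\,2^jK_j,\qquad\alpha_j=2-2^{-j}.$$
Let $E_j$ be the event that some open path, on some interval $[s,t]$, has $\sup\|Y\|\le3K_j$ and an increment $\Delta=Y(t)-Y(s)$ with
$$\|\Delta\|\ge K_j\qquad\text{and}\qquad\Psi_{\alpha_j}(\Delta)>0.$$
Put $\pi_j=\mathbb P(E_j)$. By Lemma 9(b), $E_0$ is contained in the event of Theorem 5. It is therefore enough to bound $\pi_0$ from below.

We cut an open path on $[s,t]$ into *pieces at scale $j$* as follows. Let $t_0=s$, and let $t_{k+1}$ be the first time after $t_k$ at which $\|Y-Y(t_k)\|\ge K_j$. The pieces are the restrictions to the intervals $[t_k,t_{k+1}]$, and they are followed by a remainder.

The jumps of $Y$ have size $1$. So on each piece, and on the remainder, $Y$ stays within $2K_j$ of its initial value, and each $\ell_{i,\alpha}(Y)$ stays within
$$h=2C_1K_j$$
of its initial value. Call a piece *special* if $\Psi_{\alpha_j}$ is positive on its increment.

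Translation by $(z,\tau)\in\mathbb Z^d\times\mathbb R$ adds $(z-\tau v,\delta\tau)$ to $Y$, and every point of $\mathbb R^{d+1}$ is within $1/2$ of such a vector. This gives the following covering property.

$(*)$ For $S\ge K_j$, there is a deterministic family of at most $C(S/K_j)^{d+1}$ translates of $E_j$ such that every special piece starting in $\{\|Y\|\le S\}$ realizes one of them.

**Lemma 10.** *There exists $C_3\ge1$ such that $\pi_{j+1}\le C_3\,4^{(d+1)j}\,\pi_j^2$ for all $j\ge0$.*

*Proof.* Let $\gamma$ realize $E_{j+1}$. By Lemma 9(a), there is an $i$ such that $\ell=\ell_{i,\alpha_j}$ satisfies
$$\ell(\Delta)\ge2^{-j-1}K_{j+1}/C_2=10h.$$
Cut $\gamma$ at scale $j$ and put $f=\ell(Y-Y(s))$. Consider the first piece at whose end $f>0$, and the first piece at whose end $f>5h$. Both exist, and both are special because $\ell$ is positive on their increments. We have $f\le h$ throughout the former and $f>3h$ throughout the latter, which comes later.

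Since the environment does not change in time, we need these two pieces to be disjoint in space. With $q=p_i+\alpha_j\sum_kp_k$, we have at every time $t'$
$$q\cdot\gamma(t')=\ell(Y(t'))+\big(1+d\alpha_j-(3-\alpha_j)\delta\big)\,t'.$$
The coefficient of $t'$ is positive. So for some integer $\theta$, the first piece lies in $\{q\cdot x\le\theta\}$ and the second lies in $\{q\cdot x>\theta\}$.

Now fix $i$ and two translates $E',E''$ of $E_j$. Let $\Theta$ be the least integer $\theta$ such that $E'$ is realized by a path in $\{q\cdot x\le\theta\}$. The event $\{\Theta=\theta\}$ is independent of the event that $E''$ is realized in $\{q\cdot x>\theta\}$. The probability that $E'$ and $E''$ are realized on the two sides of such a hyperplane is therefore at most
$$\sum_\theta\mathbb P(\Theta=\theta)\,\pi_j=\pi_j^2.$$
We conclude by summing over $i$ and over the pairs of translates given by $(*)$ with $S=3K_{j+1}$. ∎

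**Lemma 11.** *For fixed $K$ and $\delta$, $\liminf_j\pi_j>0$.*

*Proof.* Let $T=6C_1K_j/\delta$. Apply Proposition 7 at scale $T$, with $u=v$ and $\varepsilon=\delta/(4C_1)$, and Proposition 6(i) with $r=\lceil T\rceil$. With probability tending to $1$, there is an open path on $[0,T]$ with $\sup\|Y\|\le CT$ and $\|X(T)-X(0)\|\le2\varepsilon T$. Its increment satisfies
$$\ell_{1,\alpha_j}(\Delta)\ge(3-\alpha_j)\delta T-2C_1\varepsilon T\ge\delta T/2>h.$$
The remainder contributes at most $h$, so one of the pieces is special. By $(*)$, we get $1-o(1)\le C\delta^{-d-1}\pi_j$. ∎

*Proof of Theorem 5.* Put $z_j=C_34^{(d+1)(j+1)}\pi_j$. Lemma 10 gives $z_{j+1}\le z_j^2$. If $z_0<1$, then $\pi_j\to0$, contrary to Lemma 11. Hence $\pi_0\ge\eta:=4^{-d-1}/C_3$. ∎

## 5. Absence of vertices

The gain on the front given by Theorem 5 takes place during a random time interval, whereas Theorem 3 concerns a deterministic one. We bridge the difference with paths confined at a much smaller scale.

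*Proof of Theorem 1.* Suppose that $v$ is a vertex, and take $\beta,\eta$ from Theorem 5. Put $\eta'=\min(\beta\eta/24,\,\rho/2)$ and
$$N(K)=\sup\{n\ge0:\mathbb P(F(K,n))\ge\eta'\}.$$
The probability in this definition is nonincreasing in $n$. For large $K$,
$$cK\le N(K)\le K^{d+2}.\tag{11}$$
The upper bound is Corollary 4. The lower bound follows from (1) and from Proposition 6(i) with $r=\lceil\sqrt K\rceil$.

*Choice of the scales.* Let $Q\ge1$ be a large constant, to be fixed below. The constants $C,c$ do not depend on $Q$. By (11), there are arbitrarily large $k$ with
$$N(4Qk)\le(4Q)^{d+3}N(k),\tag{12}$$
since otherwise $N$ would grow at least like $K^{d+3}$ along a geometric sequence. We let $k\to+\infty$ along such values and set
$$K=Qk,\qquad n=C_4N(4K),\qquad m=N(k)/2.$$
Here $C_4\ge4/\beta$ is a constant large enough that $n\ge K$. By (12), $n/m$ is bounded in terms of $Q$. By the definition of $N$,
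$$\mathbb P(F(k,m))\ge\eta'\qquad\text{and}\qquad\mathbb P(F(4K,\beta n/2))<\eta'.\tag{13}$$

*Locating a gain.* A path as in Theorem 5 with $t-s\ge\beta n$ is defined on one of the at most $12/\beta$ intervals $[j\beta n/2,(j+1)\beta n/2]$ contained in $[-3n,3n]$. On that interval it realizes a deterministic translate of $F(4K,\beta n/2)$. By (13), this has total probability at most $\eta/2$. So the second alternative of Theorem 5 has probability at least $\eta/2$.

We split this event according to the index $i$, the values of $s$ and $t$ up to $m/2$, and the values of $X(s)$ and $X(t)$ up to $k$. The number of cases is bounded in terms of $Q$. We thus find a deterministic index $i$, times $s_0,t_0\in[-3n,3n]$ and vectors $a,b\in[-3K,3K]^d$ such that the following event $\mathcal R$ has probability at least $c_Q>0$. There is an open path $\gamma$ on some $[s,t]$ with
$$s\in[s_0,s_0+m/2],\qquad t\in[t_0,t_0+m/2],\qquad\sup\|X\|\le3K,$$
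$$\|X(s)-a\|\le k,\qquad\|X(t)-b\|\le k,\qquad p_i\cdot(X(t)-X(s))\ge\beta K.$$
In particular, $p_i\cdot(b-a)\ge\beta K-Ck$. Passing to a subsequence, we assume that $i$ does not depend on $k$.

*Extension to a deterministic interval.* Let $g=5\kappa k$ and $r=\lceil\sqrt k\rceil$. Define two more events:

- $F^-$: some open path $\gamma^-$ on $[s_0-g-m/2,\ s_0-g+m/2]$ has $\sup\|X_{\gamma^-}-(a+gv)\|\le k+1$;
- $F^+$: some open path $\gamma^+$ on $[t_0+g,\ t_0+g+m]$ has $\sup\|X_{\gamma^+}-(b-gv)\|\le k+1$.

Each contains a translate of $F(k,m)$. By (13) and the FKG inequality,
$$\mathbb P(\mathcal R\cap F^-\cap F^+\cap U_r)\ge c_Q\,\eta'^2-o(1).\tag{14}$$

Work on this event. Stop $\gamma^-$ at time $s-g$ and start $\gamma^+$ at time $t+g$. Both keep a duration of at least $m/2\ge2r$, by (11). Proposition 6(i) gives
$$\beta K\le p_i\cdot(\gamma(t)-\gamma(s))\le C(t-s+r),$$
so $t-s\ge cK\ge2r$. The sites $\gamma^-(s-g)$ and $\gamma(s)$ are both within $k+1$ of $a+sv$. The sites $\gamma(t)$ and $\gamma^+(t+g)$ are both within $k+1$ of $b+tv$. Since $g\ge\kappa(2k+2+r)$, Proposition 6(ii) joins the three paths.

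We obtain an open path on the deterministic interval $[s_0-g-m/2,\ t_0+g+m]$. The length $n'$ of this interval satisfies $cK\le n'\le CK^{d+2}$. Each of the two junctions lasts at most $g+4r$, so Proposition 6(i) gives $\sup\|X\|\le3K+Ck$ along the whole path. Its total gain in the direction $p_i$ is at least
$$p_i\cdot(b-a)-2g-Ck\ge\beta K-Ck.$$

We now fix $Q$ so large that this gain is at least $\beta K/2$ and that $\sup\|X\|\le4K$. The event in (14) is then contained in a translate of $G_{p_i}(\beta K/2,D,n')$, where $D$ is a constant large enough that $n'$ lies in the range allowed by Theorem 3. That theorem says that its probability tends to $0$, which contradicts (14). ∎

*Proof of Corollary 2.* Let $d=2$. Two distinct elements of $\partial\mu(v)$ are linearly independent, since both satisfy $p\cdot v=1$. By Theorem 1, $\partial\mu(v)$ is therefore a single point for every $v$. A convex function with this property is $C^1$ [17, Theorems 25.1 and 25.5]. As $\nabla\mu(v)\cdot v=1$, the level set $\{\mu=1\}$ is a $C^1$ curve.

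In any dimension, a polytope has vertices, so $A_\mu$ is not one.

Finally, let $v$ lie on a coordinate axis or a main diagonal. The lattice symmetries fixing $v$ preserve $\mu$ and act irreducibly on $v^\perp$. The differences of elements of $\partial\mu(v)$ span an invariant subspace of $v^\perp$. By Theorem 1 this subspace is not $v^\perp$, so it is $\{0\}$, and $\mu$ is differentiable at $v$. ∎

## 6. Building open paths

This section only uses the results recalled in Sections 2.2 and 2.3.

### 6.1. Proof of Proposition 6

Increasing $M$ preserves (3) and (4), so we assume that $M\ge\max(1,2de^2\lambda_{\max})$. Let $U_r$ be the event that the following three properties hold for all sites $y,y'$ and all integers $m,m'$ of norm at most $e^{\sqrt r}+1$.

(a) For every integer $u\ge r$, no walk from $y$ crosses $Mu$ or more bridges at increasing times in $[m,m+u]$.

(b) Suppose that $m'-m\ge\max(M\|y'-y\|,r)$, that an open path of duration $r$ starts at $(y,m)$, and that an open path of duration $r$ ends at $(y',m')$. Then an open path joins $(y,m)$ to $(y',m')$.

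(c) If an open path of duration $r$ starts at $(y,m)$, then an open path from $(y,m)$ visits $y'$ by time $m+M\|y'-y\|+r$.

We first bound the probability of failure for given $y,y',m,m'$.

- For (a), put $k=\lceil Mu\rceil$. The expected number of such walks with $k$ steps is at most $(2d\lambda_{\max}u)^k/k!\le e^{-u}$.
- For (b), apply (2) forward from $(y,m)$ and, by time reversal, backward from $(y',m')$. Outside an event of probability $2Ae^{-Br}$, the process from $(y,m)$ is alive at time $m'$, and $(y',m')$ is reached from $\mathbb Z^d\times\{m\}$. Estimate (4) then applies.
- For (c), use (2) and (3).

There are at most $Ce^{(2d+2)\sqrt r}$ choices of $y,y',m,m'$. Hence $\mathbb P(U_r^c)\le Ae^{-Br}$, with new constants. We take $\kappa=8M^2$.

(i) Apply (a) with $y=\gamma(s)$, $m=\lfloor s\rfloor$ and $u=\lceil t-s\rceil+r$. This gives
$$\|\gamma(t)-\gamma(s)\|\le M(t-s+2r).\tag{15}$$

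(ii) Put $m=\lfloor t\rfloor-r\in[t-2r,t-r]$ and $m'=\lceil t'\rceil+r\in[t'+r,t'+2r]$. By (15), $\gamma(m)$ is within $4Mr$ of $x$, and $\gamma'(m')$ is within $4Mr$ of $x'$. Thus
$$m'-m\ge t'-t\ge M(\|x'-x\|+8Mr)\ge\max\big(M\|\gamma'(m')-\gamma(m)\|,\,r\big).$$
Property (b) then joins $(\gamma(m),m)$ to $(\gamma'(m'),m')$.

(iii) With the same $m$, property (c) gives a path from $(\gamma(m),m)$ that visits $y$ by time $t+M(\|y-x\|+4Mr)$. ∎

### 6.2. Proof of Proposition 7

Let $T=K\mu(u)$ and $x_K=[(1-\alpha)Ku]$, where $\alpha\in(0,1)$ satisfies $\alpha\|u\|<\varepsilon$. Fix an integer $m$. For large $K$, we have $B_m\subset B_{\varepsilon K}$, and the box $x_K+B_m$ lies in $(1-\alpha/2)TA_\mu$ and within distance $\varepsilon K$ of $Ku$.

Apply (5) from each of the finitely many sites of $B_m$. With probability at least $\mathbb P(\tau^{B_m}=+\infty)-o(1)$, the sets $\xi^{B_m}_T$ and $\xi_T^{\mathbb Z^d}$ coincide on $x_K+B_m$. By time reversal and translation invariance, $\xi_T^{\mathbb Z^d}$ meets $x_K+B_m$ with probability at least $\mathbb P(\tau^{B_m}=+\infty)$.

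The required path therefore exists with probability at least $2\,\mathbb P(\tau^{B_m}=+\infty)-1-o(1)$. By (1) and ergodicity, $\mathbb P(\tau^{B_m}=+\infty)\to1$ as $m\to+\infty$. ∎
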